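# Proving Arnold diffusion in a three-dimensional optical lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Hamiltonian $H=\mathbf P^2/2+\cos x\cos y\,(1+\cos 2z)$ is nearly integrable at high energy $E$, and its Arnold web has been mapped numerically. We prove that it exhibits Arnold diffusion at every sufficiently large $E$. There are orbits that follow any prescribed itinerary along a piece of a resonance channel whose length is of order $\log E$ channel widths. Each leg takes a time at most $e^{2\sqrt E}$, and the power $\sqrt E$ is optimal. The proof uses no generic correction of the potential, no second small parameter and no numerical input.

**Simulations of Arnold diffusion and theorems about it usually concern different systems. A simulation starts from one given potential, but it cannot follow the drift far into the nearly integrable regime, where the waiting times are exponentially long. A theorem reaches that regime, but it normally needs the freedom to adjust the perturbation, because the effect that drives the drift is smaller than every order of perturbation theory. Here we compute this effect for a potential that has been used in simulations. The key is the choice of the resonance. In the channel created by a wave of maximal wave number, all other waves remain weak even close to the complex singularities of the separatrix. Their effect can then be evaluated with controlled errors and turned into drifting trajectories.**

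## I. Introduction

Arnold diffusion is the slow drift of the actions of a nearly integrable system along its resonances [1]. Seibert, Denisov, Ponomarev and Hänggi [2] mapped the resonance web of a particle in a three-dimensional periodic potential, and followed an ensemble spreading through it. Their evidence is numerical, and the available theorems do not cover their system.

These theorems are of three kinds. In the examples of Refs. [1, 3–5] the shape of the perturbation is adapted to its size $\varepsilon$. For generic smooth perturbations, a drift of order one was established in Refs. [6, 7]. A recent preprint of Gulkanov [8] treats generic analytic systems, but it does not decide a given system, prescribe the energy or bound the time. Closest to our work is the theory of systems with three time scales [9–12], in which a pendulum interacts with a fast and a slow rotator. In those papers the coupling is an independent parameter, assumed smaller than a power of the ratio of time scales. Recent work on the splitting of separatrices includes Ref. [13]. For a prescribed perturbation, the general result known to us is a displacement of order $\sqrt\varepsilon$, the width of a resonance [14].

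We prove diffusion for the Hamiltonian of Ref. [2] itself. The drift is directed along a resonance, covers an unbounded number of resonance widths, and occurs on every sufficiently high energy shell. To our knowledge this is the first such result for a system $\mathbf P^2/2+\varepsilon H_p$ with an explicit analytic potential independent of $\varepsilon$. In this normalization the drift is of order $\sqrt\varepsilon\,|\log\varepsilon|$. We do not obtain a drift of order one.

## II. Model for Arnold diffusion

The Hamiltonian is

$$H=\frac{\mathbf P^2}{2}+H_p(\mathbf X),\qquad H_p=\cos x\cos y\,(1+\cos 2z).\tag{1}$$

Its only parameter is the energy. Rescaling the momentum sphere to unit radius multiplies $H_p$ by $\varepsilon=1/(2E)$.

The potential is a sum of six plane waves. One of the longest wave vectors is $\mathbf m=(-1,1,-2)$, and we study the channel $\mathbf m\cdot\mathbf P\approx0$. The vectors

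$$\mathbf a=\tfrac13(-5,-1,2),\qquad \mathbf b=\tfrac23(-4,-2,1)$$

are orthogonal to $\mathbf m$. The channel meets the resonance $\mathbf b\cdot\mathbf P=0$ at $\mathbf P_*=\sqrt{E/7}\,(-1,3,2)$. Near this point the momentum along the channel is

$$\sigma=\mathbf b\cdot\mathbf P/|\mathbf b|.$$

On $\mathbb R^3$ we use the coordinates $X=(\theta,q)$, where $\theta=(\varphi,\psi)=(\mathbf a\cdot\mathbf X,\mathbf b\cdot\mathbf X)$ and $q=\mathbf m\cdot\mathbf X$. Then $4H_p=\cos q+f$, with

$$\begin{aligned}f={}&\cos(\varphi-\tfrac23q)+2\cos(\varphi-\psi)+2\cos(2\varphi-\psi+\tfrac13q)\\&+\cos(3\varphi-2\psi-\tfrac23q)+\cos(4\varphi-2\psi-\tfrac13q).\end{aligned}\tag{2}$$

We write these terms as $a_j\cos(k_j\cdot\theta+\beta_jq)$, $j=1,\dots,5$. Our choice of channel gives $|\beta_j|\le2/3<1$, on which the whole proof rests. The function $f$ is even and $2\pi$-periodic in $\theta$, and

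$$f(\theta+\chi,q+2\pi)=f(\theta,q),\qquad\chi=(4\pi/3,4\pi/3).\tag{3}$$

In the time $\sqrt{3/2}\,t$ the motion is governed by

$$\mathcal H=4H-1=\tfrac12\langle\xi,\xi\rangle+U(X),\qquad U=\cos q-1+f.\tag{4}$$

Here $\xi=(I,p)$ is conjugate to $(\theta,q)$, and

$$\langle\xi,\xi'\rangle=I\cdot AI'+pp',\qquad A=\frac19\begin{pmatrix}5&8\\8&14\end{pmatrix}.$$

The matrix $A$ is the Gram matrix of $\mathbf a,\mathbf b$ divided by $|\mathbf m|^2=6$. Dots refer to the new time, so that

$$\dot\psi=\tfrac{\sqrt{56}}3\,\sigma,\qquad \mathbf m\cdot\mathbf P=\sqrt{3/2}\;p.\tag{5}$$

At $\mathbf P_*$ the angle $\varphi$ rotates with the frequency

$$\Lambda=\sqrt{8E/21}.$$

From now on $\Lambda$ is sufficiently large. The constants $C$ and the symbols $O$, $o$ refer to $\Lambda\to\infty$ and are uniform in all other variables.

## III. Analytical method

We describe the stable and unstable manifolds by the Hamilton–Jacobi equation, following Sauzin [15] and Lochak, Marco and Sauzin [16]. Orbits are then found by constrained minimization, following Bessi [3], with the Jacobi metric as in Ref. [17]. We will not need exact invariant tori. Approximate solutions suffice if their error is far below the splitting, and they exist for a whole interval of frequencies.

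Fix $\eta=10^{-3}$ and $\kappa=10^{-5}$, and put

$$N=\frac{\Lambda}{4\kappa\log\Lambda},\qquad\rho=\frac\eta2\log\Lambda,\qquad\delta=e^{-12\Lambda},\qquad h=\Lambda^{-2}e^{-\pi\Lambda/2}.$$

Here $N$ is a Fourier cutoff, $\delta$ will bound the error, and $h$ will be a lower bound for the splitting. Note that $\rho N=12.5\Lambda$. "The strip $r$" means $|\mathrm{Im}\,\varphi|,|\mathrm{Im}\,\psi|\le r$.

The frequency $\omega=(\Omega,\nu)$ ranges over the complex domain

$$|\mathrm{Re}\,\Omega-\Lambda|<\log\Lambda,\qquad1<\mathrm{Re}\,\nu<\kappa\log\Lambda,\qquad|\mathrm{Im}\,\Omega|,|\mathrm{Im}\,\nu|<\tfrac12 .$$

For $k=(k_\varphi,k_\psi)\in\mathbb Z^2$ write $|k|=|k_\varphi|+|k_\psi|$ and $\mu=k\cdot\omega$. If $0<|k|\le N$, then

$$|\mathrm{Re}\,\mu|\ge|k|\ge2|\mathrm{Im}\,\mu|,\qquad\text{and}\qquad|\mathrm{Re}\,\mu|\ge\Lambda/2\ \text{ if }k_\varphi\ne0.\tag{6}$$

Let $c=A^{-1}\omega$ and $s=\tan(q/4)$, so that $\partial_q=\frac14(1+s^2)\partial_s$. For

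$$S=c\cdot\theta+4[1-\cos(q/2)]+W(\theta,q)$$

we have

$$\mathcal H(X,\nabla S)=\tfrac12c\cdot Ac+\mathcal LW+f+Q(W),\tag{7}$$

where $\nabla=(\partial_\theta,\partial_q)$, $\mathcal L=\omega\cdot\partial_\theta+s\partial_s$ and $Q(W)=\frac12\langle\nabla W,\nabla W\rangle$.

Since $e^{i\beta q}=[(1+is)/(1-is)]^{2\beta}$, the function $f$ is singular at $s=\pm i$. We approach these points within the domain

$$D=\{0\}\cup\{\pm e^{-r+i\tau}:\ r\ge0,\ |\tau|\le\tau_*+r\},\qquad\tau_*=\pi/2-1/\Lambda .$$

It contains the disc $|s|\le e^{-1/\Lambda}$ and the segment $[-1,1]$, which corresponds to $|q|\le\pi$. Put

$$d(s)=|1+s^2|,\qquad\ell(s)=\min\{\tfrac12,\ 1+\Lambda^{-1}-|s|\}.$$

On $D$ we have $d\ge1/(C\Lambda)$. For $g=\sum g_k(s)e^{ik\cdot\theta}$, with coefficients continuous on $D$ and holomorphic inside, define

$$\|g\|_\alpha=\sum_k\sup_D\,(\Lambda^2\ell)^{\eta|k|}\,d^{\alpha}\,|g_k|,\qquad[g]=g_0(0).$$

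Then $\|gg'\|_{\alpha+\alpha'}\le\|g\|_\alpha\|g'\|_{\alpha'}$, and $|g|\le d^{-\alpha}\|g\|_\alpha$ on the strip $2\rho$.

For $g$ of degree at most $N$ in $\theta$, we invert $\mathcal L$ along spirals. If $k\neq0$, put $\lambda=1-i\,\mathrm{sign}\,\mathrm{Re}\,\mu$ and

$$(Gg)_k(s)=\lambda\int_0^\infty e^{-i\mu\lambda r}g_k(se^{-\lambda r})\,dr.\tag{8}$$

For $k=0$ put $(Gg)_0=\int_0^\infty(g_0(se^{-r})-[g])\,dr$. The paths stay in $D$, and $|e^{-i\mu\lambda r}|\le e^{-|\mathrm{Re}\,\mu|r/2}$ by (6). Integration by parts gives $\mathcal LGg=g-[g]$.

**Lemma 1 (approximate unstable manifolds).** *There are a function $W$ with $[W]=0$ and a number $\mathcal E(\omega)=\frac12c\cdot Ac+O(\Lambda^{-1.95})$ such that*

$$\mathcal H(X,\nabla S)=\mathcal E(\omega)+R,\qquad|R|\le\delta,\tag{9}$$

*for $s\in D$ and $\theta$ in the strip $\rho$. They are holomorphic in $\omega$ and real for real arguments. With $W_1=-Gf$ and $W_2=-GQ(W_1)$,*

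$$\begin{gathered}\|\nabla W\|_{4/3},\ \|\nabla W_1\|_{4/3}\le\Lambda^{-0.98},\qquad\|\nabla(W-W_1)\|_{5/3}\le C\Lambda^{-1.95},\\\|\nabla(W-W_1-W_2)\|_{5/3}\le C\Lambda^{-2.55}.\end{gathered}\tag{10}$$

*Proof.* Write $s_r=se^{-\lambda r}$. For $s\in D$,

$$d(s_r)\ge\frac{d(s)+\min(r,1)}C,\qquad e^r\ell(s_r)\ge\ell(s)+\frac r2,\qquad\ell(s)\le Cd(s).\tag{11}$$

The first inequality follows from $d(s_r)\ge1-e^{-2r}$ and $|s^2-s_r^2|\le C\min(r,1)$. The second follows from $e^r\ge1+r$, for either branch of the minimum defining $\ell(s_r)$. The third follows from $d\ge1-|s|$ and $d\ge1/(C\Lambda)$.

We claim that

$$\|\nabla Gg\|_{5/3}\le C\|g\|_{8/3}.\tag{12}$$

It suffices to treat one harmonic of norm one. Since $\ell(s_r)\ge\ell(s)$, Eqs. (8) and (11) give

$$|\mu(Gg)_k|\le C(\Lambda^2\ell)^{-\eta|k|}d^{-8/3}.$$

By $\mathcal LGg=g-[g]$, the same bound holds for $s\partial_s(Gg)_k$, including $k=0$. The factor $1+s^2$ in $\partial_q$ gains one power of $d$. This proves the claim for $\partial_q$ when $|s|\ge1/2$. On $|s|\le1/2$, where $\ell$ is constant and $d$ is comparable to one, it follows from the maximum principle.

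For $\partial_\theta$ we need

$$|k|\int_0^\infty e^{-|k|r/2}\Big[\frac{\ell(s)}{\ell(s_r)}\Big]^{\eta|k|}d(s_r)^{-8/3}\,dr\le Cd(s)^{-5/3}.$$

If $\eta|k|\le2$, integrate the first inequality in (11). If $\eta|k|>2$, the first two inequalities bound the left side by

$$C|k|\,d(s)^{-8/3}\int_0^\infty\Big(1+\frac r{2\ell(s)}\Big)^{-\eta|k|}dr\le C\ell(s)\,d(s)^{-8/3},$$

and the third completes the proof of (12).

The harmonics of $f$ have $|k|\le6$ and $k_\varphi\ne0$. They satisfy $|f_k|\le Cd^{-4/3}$ and $|\partial_sf_k|\le Cd^{-7/3}$. Using (6) in (8) and in its $s$-derivative, we obtain

$$\|\nabla W_1\|_{4/3}\le C\Lambda^{-1+12\eta}=C\Lambda^{-0.988}.$$

Let $\Pi$ be the truncation to $|k|\le N$. We set $W=W_1+Gg$ and solve

$$g=-\Pi Q(W_1+Gg)$$

in the ball $\|g\|_{8/3}\le\Lambda^{-1.95}$. By (12), $\|\nabla Gg\|_{4/3}\le C\Lambda^{1/3}\|g\|_{8/3}$. On the ball we therefore have $\|\nabla W\|_{4/3}\le\Lambda^{-0.98}$ and $\|Q(W)\|_{8/3}\le C\Lambda^{-1.96}$. The map preserves the ball, and its Lipschitz constant is at most $C\Lambda^{1/3-0.98}\le\Lambda^{-0.6}$. Its fixed point satisfies $\|g+Q(W_1)\|_{8/3}\le\Lambda^{-2.55}$. Together with (12), this proves (10).

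By (7), Eq. (9) holds with $\mathcal E=\frac12c\cdot Ac-[g]$ and $R=(1-\Pi)Q(W)$. On the strip $\rho$ we have $|R|\le C\Lambda^{8/3}e^{-\rho N}\le\delta$.

The iterates are holomorphic in $\omega$ and converge uniformly. For real $\omega$ the operator $G$ preserves real functions, because it divides each nonconstant monomial $s^ne^{ik\cdot\theta}$ by $n+i\mu$. ∎

We now fix the energy. Since

$$\tfrac12c\cdot Ac=\tfrac{21}2\big(\Omega-\tfrac47\nu\big)^2+\tfrac9{28}\nu^2,\qquad4E=\tfrac{21}2\Lambda^2,$$

the equation $\mathcal E(\omega)=4E-1$ has a real solution $\Omega(\nu)=\Lambda+\frac47\nu+o(1)$ for each $\nu\in[2,\kappa\log\Lambda-1]$. We call these frequencies *admissible*. Cauchy estimates in $\omega$ show that $\Omega'(\nu)$ is bounded and that $\bar\omega:=\partial_c\mathcal E=\omega+o(1)$. They also show that $W$, $\nabla W$ and their $\omega$-derivatives are $O(\Lambda^{-0.98})$ on the real slab $|q|\le\pi$.

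Orbits of energy $\mathcal E=4E-1$ are geodesics of the Jacobi metric. For a curve $X(t)$, put $\xi=(A^{-1}\dot\theta,\dot q)$ and $|\xi|^2=\langle\xi,\xi\rangle$. Its Jacobi length is $\int\sqrt{2(\mathcal E-U)}\,|\xi|\,dt\le\int(\frac12|\xi|^2+\mathcal E-U)\,dt$. Completing the square gives, for any continuous and piecewise smooth function $u$,

$$\text{length}\le u(\text{end})-u(\text{start})+\int\Big[\tfrac12|\xi-\nabla u|^2+\mathcal E-\mathcal H(X,\nabla u)\Big]dt.\tag{13}$$

Equality holds if the curve is parametrized so that $\mathcal H(X,\xi)=\mathcal E$.

Let $\mathcal A(X,X')$ be the least length of a curve from $X$ to $X'$ within the slab $|q|\le4$. Put $S^+=S$ and $S^-(X)=-S(-X)$. Since $U$ is even, $S^-$ also satisfies (9), with remainder $R(-X)$. It describes the stable manifold.

**Lemma 2 (passage near the saddle).** *Let $\omega$ be admissible, $T=\Lambda/h$, and $C_0$ a fixed constant. Suppose that $X=(\theta,-\pi)$ and $X'=(\theta',\pi)$ satisfy $|\theta'-\theta-2T\bar\omega|\le C_0$. Then*

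$$\mathcal A(X,X')=S^+(X')-S^-(X)-Y_0+o(h),\tag{14}$$

*where $Y_0$ depends only on $\omega$. Every minimizer is an orbit of (4), with duration between $T/C$ and $CT$. Along it*

$$\dot\theta=\omega+O(\Lambda^{-0.98}),\qquad|p|\le2+o(1),\tag{15}$$

*and $p=2+o(1)$ at both ends.*

*Proof. Step 1: an almost invariant torus.* Let $Y=S^+-S^-$. For complex $|q|\le1$ and $\theta$ in the strip $2\rho$, both $\nabla W$ and $\partial_q\nabla W$ are $O(\Lambda^{-0.98})$. Hence $\partial_qY=4\sin(q/2)+O(\Lambda^{-0.98})$ has a unique zero $q_*(\theta)=O(\Lambda^{-0.98})$ there, holomorphic in $\theta$. Put

$$Y_*(\theta)=Y(\theta,q_*(\theta)),\qquad Y_0=Y_*(0),\qquad\zeta=q-q_*(\theta).$$

Subtracting the two equations (9) gives

$$\langle\bar\xi,\nabla Y\rangle=R(X)-R(-X),\qquad\bar\xi=\tfrac12\nabla(S^++S^-)=(c,0)+o(1).\tag{16}$$

On the surface $\zeta=0$ this reads $(\omega+o(1))\cdot\partial_\theta Y_*=O(\delta)$, uniformly on the strip $\rho$. Let $\|\cdot\|$ be the sum of the moduli of the Fourier coefficients. We use (6) for $|k|\le N$, and the boundedness of $Y_*$ on the strip $2\rho$ for $|k|>N$. This gives

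$$\|\partial_\theta Y_*\|\le\|\omega\cdot\partial_\theta Y_*\|+\delta\le o(1)\|\partial_\theta Y_*\|+C\delta.$$

Thus $\nabla Y=O(\delta)$ and $Y=Y_0+O(\delta)$ on the real surface $\zeta=0$.

On this surface $\nabla\partial_qY=(\partial_q^2Y)\nabla\zeta$, with $\partial_q^2Y=2+o(1)$. Differentiating (16) in $q$ therefore gives $\langle\bar\xi,\nabla\zeta\rangle=O(\delta)$ there, and so $\langle\nabla S^\pm,\nabla\zeta\rangle=O(\delta)$. On the whole slab $|q|\le\pi$,

$$\langle\nabla S^\pm,\nabla\zeta\rangle=\pm2\sin(q/2)-\omega\cdot\partial_\theta q_*+o(1),$$

and the $q$-derivative of the last term is $o(1)$ for $|q|\le1$. Subtracting the value at $q=q_*(\theta)$, we find

$$\langle\nabla S^\pm,\nabla\zeta\rangle=\pm b^\pm(X)\,\zeta+O(\delta),\qquad b^\pm\ge\tfrac12.\tag{17}$$

The angles $\Theta^\pm=\partial_cS^\pm$ are $C^1$-close to $\theta$. Differentiating (9) in $c$ gives

$$\langle\nabla S^\pm,\nabla\Theta^\pm\rangle=\bar\omega+O(\delta).\tag{18}$$

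*Step 2: upper bound.* Start at $X$ and follow the vector field $\xi=\nabla S^-$ for the time $T$. The curve stays in $|q|\le\pi$, since the field points inward at $q=\pm\pi$. By (17) and (18), its endpoint $X_-$ satisfies $\zeta(X_-)=O(\delta)$ and

$$w:=\Theta^+(X')-\Theta^+(X_-)-T\bar\omega=O(1).$$

The coordinates $(\Theta^+,\zeta)$ are $C^1$-close to $(\theta,q)$. To the velocity given by $\xi=\nabla S^+$, add the vector with components $(w/T,0)$ in these coordinates. Follow the resulting field backward from $X'$ for the time $T$. By (17) and (18), we arrive at a point $X_+$ with $|X_+-X_-|\le C\delta T$.

Join $X_-$ to $X_+$ by a segment, and apply (13) to the two long curves with $u=S^-$ and $u=S^+$, respectively. The result is

$$\mathcal A(X,X')\le S^+(X')-S^-(X)-Y_0+C/T+C\Lambda\delta T.\tag{19}$$

The last two terms are $o(h)$.

*Step 3: lower bound.* Define $u=S^-$ for $-\pi\le q\le q_*$, and $u=S^+-Y_*(\theta)$ for $q_*\le q\le\pi$. This function is continuous, and on $|q|\le\pi$

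$$\mathcal H(X,\nabla u)=\mathcal E+O(\Lambda\delta),\qquad\nabla u=\big(c,\,2|\sin(q/2)|\big)+O(\Lambda^{-0.98}).\tag{20}$$

For $\pi\le\pm q\le4$ extend it by $u(\theta,q)=u(\theta,\pm\pi)+v(\theta,q)-v(\theta,\pm\pi)$, where

$$v=-\sum_j\frac{a_j\sin(k_j\cdot\theta+\beta_jq)}{k_j\cdot\omega},\qquad\omega\cdot\partial_\theta v=-f.\tag{21}$$

Equations (7) and (9) give $\omega\cdot\partial_\theta W+f=o(1)$ at $q=\pi$. In the extension region we therefore have $\nabla u=(c,0)+o(1)$ and $\omega\cdot(\partial_\theta u-c)+f=o(1)$. Hence

$$\mathcal E-\mathcal H(X,\nabla u)=1-\cos q+o(1)\ge1\qquad(\pi<|q|\le4).$$

Parametrize a minimizer by $\mathcal H=\mathcal E$. Its speed is comparable to $\Lambda$, its displacement is comparable to $\Lambda T$, and its length is at most $C\Lambda^2T$ by (19). Its duration is thus comparable to $T$. The equality case of (13), combined with (19), proves (14). It also gives

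$$\int|\xi-\nabla u|^2dt+\mathrm{meas}\{t:|q|>\pi\}=o(h).\tag{22}$$

By (22), the total variation of $q$ in the region $|q|>\pi$ is $o(h)$. The minimizer therefore never touches $|q|=4$. It is a true orbit, and $|\dot\xi|\le C$ along it. Again by (22), every time interval of length $1/\Lambda$ contains an instant with $|q|\le\pi$ and $|\xi-\nabla u|\le1/\Lambda$. Now (20) yields (15) and the values of $p$ at the ends. ∎

## IV. Main results of the analysis

By (3), the stable manifold of the next saddle, $q=2\pi$, is generated by $S^-(\theta-\chi,q-2\pi)$. On the section $q=\pi$, the difference between $S^+$ and this function is a constant plus

$$\Delta(\theta)=W(\theta,\pi)+W(\chi-\theta,\pi).\tag{23}$$

To evaluate this splitting function we use the Melnikov–Arnold integrals [18]

$$M_\beta(\mu)=\int\exp\big[i\mu t+i\beta(4\arctan e^t-\pi)\big]\,dt,\qquad\mu>0.$$

The path runs from $(-1+i)\infty$ through $0$ to $(1+i)\infty$. We have $M_0=0$. Shifting the path by $i$ gives $|M_\beta(\mu)|\le Ce^{-\mu}$ for $\mu\ge1$ and $|\beta|\le2/3$.

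At $t=i\pi/2+t'$ the factor containing $\beta$ equals $[i\tanh(t'/2)]^{2\beta}$. Moving the path up to this singularity and using Hankel's formula, we obtain

$$M(\mu):=M_{-2/3}(\mu)\sim\frac{2^{7/3}\pi}{\Gamma(4/3)}\,\mu^{1/3}e^{-\pi\mu/2}\qquad(\mu\to\infty).\tag{24}$$

As in Refs. [11, 15], the exponentially small part of $\Delta$ becomes visible only after a change of angles.

**Theorem 1 (splitting).** *For every admissible $\omega$ there is a real diffeomorphism $\Phi=\mathrm{id}+O(\Lambda^{-0.6})$ of the torus such that*

$$\Delta(\Phi(\varphi,\psi))=F(\psi)-M(\Omega)\cos(\varphi-2\pi/3)+O(e^{-\pi\Omega/2}),\tag{25}$$

*where $F$ depends on $\psi$ alone and*

$$F(\psi)=\mathrm{const}+\frac{M(\nu)}{3\Omega(\Omega-\nu)}\cos(\psi-2\pi/3)+O(\Lambda^{-2.55}).\tag{26}$$

*Proof. Step 1: a transport equation.* Consider the arc $s=e^{i\tau}$, $|\tau|\le\tau_*$, on which $d=2\cos\tau$. The reflection $q\mapsto2\pi-q$ acts there as $\tau\mapsto-\tau$. Hence $\hat W(\theta,q)=-W(\chi-\theta,2\pi-q)$ is defined on the arc. By (3) and the evenness of $f$, it satisfies the same equation as $W$, with a remainder bounded by $\delta$.

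Put $\Delta(\theta,\tau)=W-\hat W$ and $Z=W+\hat W$. At $\tau=0$ the first function is (23). Define $\Delta_1,Z_1$ from $W_1$, and $\Delta_2$ from $W_2$, in the same way.

On the arc, $s\partial_s=-i\partial_\tau$ and $\partial_q=\frac12\cos\tau\;s\partial_s$. Subtracting the equations for $W$ and $\hat W$ gives

$$\partial_\tau\Delta+(i\omega+B)\cdot\partial_\theta\Delta=O(\delta),\tag{27}$$

where

$$B=i\,\frac{\frac12A\partial_\theta Z-\alpha\omega}{1+\alpha},\qquad\alpha=\tfrac14\cos\tau\;\partial_qZ .$$

Let $B_1$ be obtained from $B$ by replacing $Z$ with $Z_1$ and dropping the denominator. It contains only the ten harmonics of $f$. From (10) and $d\ge1/(C\Lambda)$ we have, on the strip $\rho$,

$$|\alpha|\le\frac{C\Lambda^{-0.98}}{d^{1/3}},\qquad|B|+|B_1|\le\frac{C\Lambda^{0.02}}{d^{1/3}},\qquad|B-B_1|\le\frac{C\Lambda^{-0.95}}{d^{2/3}}.\tag{28}$$

Both powers of $d$ are integrable in $\tau$.

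*Step 2: removal of $B$.* We adapt the straightening of Ref. [15]. Let $|B|_\varrho$ be the integral over $\tau$ of the supremum of $|B|$ on the strip $\varrho$. The equation $(\partial_\tau+i\omega\cdot\partial_\theta)\gamma=-B$ is solved by

$$\gamma_k(\tau)=\int_\tau^{\tau_k}e^{\mu(\tau-\tau')}B_k(\tau')\,d\tau',\qquad\tau_k=\tau_*\,\mathrm{sign}\,\mu,\tag{29}$$

with $\mathrm{sign}\,0=0$. The exponential is at most one, so no small divisor occurs. For $r\le1$ we get $|\gamma|\le Cr^{-2}|B|_\varrho$ on the strip $\varrho-r$.

In the new angles $\theta+\gamma$, the field $B$ is replaced by

$$B^{\rm new}=(B\cdot\partial_\theta\gamma)\circ(\mathrm{id}+\gamma)^{-1}.$$

If $r^{-3}|B|_\varrho$ is small, the inverse map exists on the strip $\varrho-3r$, and

$$|B^{\rm new}|_{\varrho-3r}\le Cr^{-3}|B|_\varrho^2.\tag{30}$$

The initial bound $|B|_\rho\le C\Lambda^{0.02}$ is not small, so the first step needs a separate estimate. The harmonics of $B_1$ have $|\mu|\ge\Lambda/2$. By (28) and (29), on the strip $\rho-1$,

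$$|\gamma|\le C\Lambda^{0.02+1/3-1}+C\Lambda^{-0.95}\le C\Lambda^{-0.64}.$$

Hence $|B^{\rm new}|_{\rho-3}\le C\Lambda^{-0.62}$. From here we iterate (30) with $r=\frac12,\frac14,\dots$ The norms decrease superexponentially, and we stop once they are below $\delta^2$.

The composition of the inverse maps is a map $\Phi(\theta,\tau)=\theta+O(\Lambda^{-0.6})$, defined on the strip $\rho-6$. The function $\tilde\Delta=\Delta\circ\Phi$ satisfies

$$\big|(\partial_\tau+i\omega\cdot\partial_\theta)\tilde\Delta\big|_{\rho/2}\le C\delta.\tag{31}$$

Every step preserves the symmetries $\overline{B(\theta,\tau)}=-B(\bar\theta,-\tau)$ and $\overline{\gamma(\theta,\tau)}=\gamma(\bar\theta,-\tau)$. Thus $\Phi(\cdot,0)$ is a real diffeomorphism. This is the map in the theorem, and we let $F$ be the $\varphi$-average of $\tilde\Delta(\cdot,0)$.

*Step 3: the fast harmonics.* On the strip $\rho/2$, and for all $|\tau|\le\tau_*$, the bounds (10) give

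$$|\tilde\Delta-\Delta|\le C\Lambda^{-0.6+4/3-0.98}=o(1),\qquad|\partial_\theta(\Delta-\Delta_1)|\le C\Lambda^{5/3-1.95}=o(1).$$

Therefore $|\tilde\Delta_k(\tau)-\Delta_{1,k}(\tau)|\le e^{-\rho|k|/2}$ for $k\ne0$. Moreover $\mathcal L\Delta_1=0$. Integrating (31) from $\tau_k$ to $0$, we find

$$|\tilde\Delta_k(0)-\Delta_{1,k}(0)|\le\big(e^{-|\mu|\tau_*}+C\delta\big)e^{-\rho|k|/2}.\tag{32}$$

If $k_\varphi\ne0$, then $|\mu|\ge\Omega-\nu|k|$. Since $\rho/2\ge25\nu$, the sum of (32) over these $k$ is $O(e^{-\pi\Omega/2})$.

We compute $\Delta_1$ from (8) at $s=1$. The two terms in (23) supply the two halves of the path defining $M_\beta$. Using $k_j\cdot\chi+2\pi\beta_j\in2\pi\mathbb Z$, we obtain

$$\Delta_1(\theta,0)=-\sum_ja_jM_{\beta_j}(k_j\cdot\omega)\cos(k_j\cdot\theta+\pi\beta_j).\tag{33}$$

The term $j=1$ is the one displayed in (25), and the term $j=2$ vanishes. The others are $O(e^{-2\Omega+2\nu})$. This proves (25).

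*Step 4: the slow harmonics.* Now let $\tau=0$ and let $\theta$ be real. By (33), $\Delta_1$ and its derivatives are exponentially small. Thus (10) gives $\partial_\theta\Delta=O(\Lambda^{-1.95})$, and then

$$\tilde\Delta=\Delta+O(\Lambda^{-2.55})=\mathrm{const}+\Delta_2+O(\Lambda^{-2.55}).$$

The integration paths issuing from $s=1$ have $d\ge1/C$. On them, one integration by parts in (8) gives $\nabla W_1=\nabla v+O(\Lambda^{-2})$, with $v$ as in (21).

Only the first two waves in (2) have the same $k_\varphi$. For them $a_1a_2=2$ and $\langle(k_1,\beta_1),(k_2,\beta_2)\rangle=-1/3$. The $\varphi$-average of $Q(W_1)$ on these paths is therefore

$$\mathrm{const}-\frac{\cos(\psi-\frac23q)}{3\Omega(\Omega-\nu)}+O(\Lambda^{-3}).$$

This wave is also invariant under (3). Applying the computation (33) to it proves (26). ∎

Theorem 1 provides a well in which the angles can be trapped. By (24), we can fix $\nu_0\ge2$ such that $M(\nu)\ge e^{-\pi\nu/2}$ for $\nu\ge\nu_0$. For admissible frequencies with $\nu\ge\nu_0$, the amplitude in (26) then exceeds $\Lambda^{-2.1}$. Let $\mathcal B$ be the image, under the lift of $\Phi$ to $\mathbb R^2$, of the square

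$$|\varphi-2\pi/3|\le\pi,\qquad|\psi-5\pi/3|\le\pi .$$

On the sides $\psi=5\pi/3\pm\pi$, the function $\Delta\circ\Phi$ exceeds its value at the center by at least $\Lambda^{-2.1}$. On the other two sides we compare with the point $(2\pi/3,\psi)$. The term $F(\psi)$ cancels exactly, and the excess is $(2+o(1))M(\Omega)\ge h$. Hence

$$\min_{\partial\mathcal B}\Delta\ge\min_{\mathcal B}\Delta+h.\tag{34}$$

We can now state the main result, in the original variables and time.

**Theorem 2 (Arnold diffusion).** *There are constants $\sigma_*$ and $E_*$ with the following property. Let $E\ge E_*$, and let $\sigma_0,\sigma_1,\dots$ be any sequence in the interval*

$$[\sigma_*,\ 10^{-6}\log E].$$

*Then the system (1) has an orbit of energy $E$ with $|\mathbf m\cdot\mathbf P(t)|\le3$ for all $t\ge0$, and there are times $0=t_0<t_1<\dots$ such that*

$$|\sigma(t)-\sigma_i|\le E^{-0.4}\quad\text{for }t_i\le t\le t_i+E,\qquad E\le t_{i+1}-t_i\le e^{2\sqrt E}.$$

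*Proof.* Put $\sigma_*=3\nu_0/\sqrt{56}$. The numbers $\sqrt{56}\,\sigma_i/3$ then lie in $[\nu_0,\kappa\log\Lambda-1]$.

Consider first a finite itinerary. Choose admissible frequencies $\omega_1,\dots,\omega_J$ whose components $\nu_j\ge\nu_0$ pass through these numbers in order, at distinct indices, with $|\nu_{j+1}-\nu_j|\le h/\Lambda$. At most $\Lambda h^{-1}\log\Lambda$ steps are needed for each leg. We mark the objects belonging to $\omega_j$ with the superscript $(j)$.

For $0<j<J$, let $\mathcal B_j$ be a translate of $\mathcal B^{(j)}$ by a vector of $2\pi\mathbb Z^2$. Let $\mathcal B_0$ and $\mathcal B_J$ be single points. All these sets have bounded diameter, so we can choose them successively in such a way that

$$|\theta_j-(\theta_{j-1}-\chi)-2T\bar\omega^{(j)}|\le C_0\qquad\text{for all }\theta_{j-1}\in\mathcal B_{j-1},\ \theta_j\in\mathcal B_j,$$

with an absolute constant $C_0$. Minimize the continuous function

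$$\sum_{j=1}^J\mathcal A\big((\theta_{j-1}-\chi,-\pi),\,(\theta_j,\pi)\big)$$

over the compact set $\mathcal B_0\times\dots\times\mathcal B_J$.

For $0<j<J$, exactly two terms contain $\theta_j$. By Lemma 2, their sum is

$$S^{(j)}(\theta_j,\pi)+S^{(j+1)}(\chi-\theta_j,\pi)+o(h),$$

up to a quantity independent of $\theta_j$. Since $|\omega_{j+1}-\omega_j|=o(h)$, this equals $\mathrm{const}+\Delta^{(j)}(\theta_j)+o(h)$ on $\mathcal B_j$. By (34), the minimizing $\theta_j$ is an interior point. This comparison involves only two terms, so the errors do not accumulate with $J$.

Take a minimizing curve for each term and translate the $j$th one by $(j\chi,2\pi j)$. By (3) and Lemma 2, the translated curves are orbits, and consecutive ones share an endpoint. The first variation with respect to the interior point $\theta_j$ shows that $I$ is continuous there. The two orbits have the same energy and both have $p>0$, so $p$ is continuous too. The curves therefore form a single orbit.

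By (5) and (15), this orbit has $|\mathbf m\cdot\mathbf P|\le\sqrt6+o(1)<3$. Let $t_i$ be the starting time of the piece assigned to $\sigma_i$. That piece lasts much longer than $E$, and on it $|\sigma-\sigma_i|\le C\Lambda^{-0.98}<E^{-0.4}$. Finally,

$$t_{i+1}-t_i\le CT\,\Lambda h^{-1}\log\Lambda=C\Lambda^6\log\Lambda\;e^{\pi\Lambda}\le e^{2\sqrt E},$$

because $\pi\sqrt{8/21}<1.94$.

For an infinite itinerary, apply this to its initial segments. The energy shell is compact modulo the periods of the potential, and the bounds on $t_{i+1}-t_i$ are uniform. Along a diagonal subsequence the initial conditions and all the $t_i$ converge. The limit orbit has the stated properties. ∎

To show that the time scale is optimal, we use the local Nekhoroshev theorem of Lochak [19] and Pöschel [20], in the following case. Let $H_p$ be analytic on the torus, and let $\mathbf n$ be a unit vector of rational direction. For every $r>0$ there are $r',c'>0$ such that, for small $\varepsilon$, every orbit of $\mathbf P^2/2+\varepsilon H_p$ with $|\mathbf P(0)-\mathbf n|\le r\sqrt\varepsilon$ satisfies

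$$|\mathbf P(t)-\mathbf P(0)|\le r'\sqrt\varepsilon\qquad\text{for }|t|\le\exp(c'/\sqrt\varepsilon).$$

**Corollary (diffusion time).** *Consider the orbits of (1) with energy $E$ and $|\mathbf P(0)-\mathbf P_*|\le\sigma_*+2$. Let $t_A(E)$ be the infimum of the positive times at which one of them has $|\mathbf P(t)-\mathbf P(0)|\ge10^{-7}\log E$. There is $c_1>0$ such that, for all large $E$,*

$$c_1\sqrt E\le\log t_A(E)\le2\sqrt E.$$

*Proof.* The lower bound is the theorem just quoted, with $\varepsilon=1/(2E)$ and $\mathbf n=\mathbf P_*/|\mathbf P_*|$. For the upper bound take $\sigma_0=\sigma_*$ and $\sigma_1=10^{-6}\log E$ in Theorem 2. By (15), the orbit constructed there starts within $\sigma_*+2$ of $\mathbf P_*$. ∎

## V. Conclusions

We have proved that the lattice (1) has Arnold diffusion on every sufficiently high energy shell. The orbits stay in a channel of bounded width and travel back and forth along it, in any prescribed order, over a distance that grows like $\log E$. The drift is driven by a splitting whose leading term is given by (24) and (25), and the logarithm of the diffusion time is of exact order $\sqrt E$. Each stop lasts long enough to be registered by the finite-time velocity used for the maps of Ref. [2].

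In comparison with the earlier work on three time scales [9–12], the geometry of the lattice replaces the assumption of weak coupling. Near the complex singularity of the separatrix, the pendulum potential grows like $d^{-2}$ while the other waves grow at most like $d^{-4/3}$. That such a gap in singularity orders validates the Melnikov approximation is known for a periodically forced pendulum [21]. Here it follows from $\mathbf m$ being a longest wave vector, and it remains effective with two frequencies and with the back reaction on both rotators.

The result is local and asymptotic. Its constants have not been optimized, and it says nothing about the energies $E=15$ and $E=400$ of the simulations. The logarithmic range comes from the summation of (32), which requires the slow frequency to be smaller than a multiple of the strip width $\rho=O(\log E)$. Whether orbits of (1) can cross a fixed fraction of the momentum sphere at all high energies remains open.
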